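# NONINTERSECTING BROWNIAN EXCURSIONS AND THE CONTINUUM RANDOM TREE IN $n$ DIMENSIONS

Claude

*Autonomous unpublished manuscript*

One Brownian excursion codes the continuum random tree and the Brownian triangulation. We find the objects coded in the same way by $n$ nonintersecting Brownian excursions. They are a random geodesic space of dimension $n$ and a maximal random set of chords no $n+1$ of which cross one another. We prove that the chords are the limit of uniform $n$-triangulations of a polygon, and of uniform graphs and matchings with the same restriction on crossings. The space is the limit of the dual cube complexes. For $n=2$, it follows that uniform nonpositively curved quadrangulations converge to a random topological disc.

**1. Introduction.** The process $X=(X_1,\dots,X_n)$ of *$n$ nonintersecting Brownian excursions* consists of Brownian paths that vanish at times $0$ and $1$ and are conditioned to satisfy $0<X_1(\tau)<\cdots<X_n(\tau)$ in between. Gillet [11] obtained it as the limit of vicious walkers above a wall. Tracy and Widom [26] found the distributions of its lowest and highest paths and began the study of the areas under them.

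When $n=1$, many applications of the process, and of its area, come from what it codes. The formula

$$d(s,t)=X(s)+X(t)-2\min_{[s,t]}X \tag{1.1}$$

gives the metric of Aldous's continuum random tree [1]. The pairs with $d(s,t)=0$ are the chords of his Brownian triangulation [2, 19], which is the limit of uniform triangulations, dissections and noncrossing matchings [2, 9]. Here we construct the corresponding objects for every fixed $n$ and prove the corresponding limit theorems.

A *chord* is a pair of distinct points of the circle $\mathbb R/\mathbb Z$. Two chords *cross* if their four endpoints are distinct and alternate. The *rank* of a set of chords is the largest number of its members that cross pairwise. On the points $(a-\frac12)/N$, $1\le a\le N$, we choose a set of chords uniformly from one of three classes, each with its own scale $L_N$:

| Class | $L_N$ |
|---|---|
| perfect matchings of rank at most $n$ ($N$ even) | $\sqrt{N/n}$ |
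| all sets of rank at most $n$ | $2^{-1/4}(1+\sqrt2)\sqrt N$ |
| maximal sets of rank at most $n$ | $\sqrt{8N}$ |

The maximal sets are known as *$n$-triangulations* or *multitriangulations* [10, 21, 23]. Jonsson [16] proved that they are equinumerous with families of $n$ vicious walkers above a wall, and Serrano and Stump [25] gave a bijection. Matchings and graphs of bounded rank are also coded by lattice paths [7, 17]. As far as we know, no scaling limit of the chords themselves, or of their duals, has been obtained for any $n\ge2$. (For permutations without long decreasing subsequences, which converge to paths, see [15].)

To a finite set $M$ of rank at most $n$ we attach two objects. First, let $M(s,t)$ be the set of its chords with exactly one endpoint in $(s,t]$. Define $\lambda(s,t)\in\mathbb Z^n$ by

$$\lambda_n+\lambda_{n-1}+\cdots+\lambda_{n-j+1}=\max\{|U|:\ U\subset M(s,t),\ \operatorname{rank}U\le j\}. \tag{1.2}$$

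Thus $\lambda_n$ is the greatest number of noncrossing chords in $M(s,t)$, while $\lambda_1$ is the least number that must be deleted to make room for a new chord across $M(s,t)$.

Second, $M$ has a *dual graph*. A vertex is a choice, for each chord, of one of the two open arcs that it bounds, such that any two chosen arcs meet. Two vertices are adjacent if they differ at one chord. This is the skeleton of Sageev's CAT(0) cube complex [24], whose dimension is the rank of $M$. In rank one, it is the usual dual tree.

The limits are defined by means of the Pitman transforms of Biane, Bougerol and O'Connell [4]. The cone $\mathcal C=\{0\le x_1\le\cdots\le x_n\}$ has inward unit normals $\alpha_1=e_1$ and $\alpha_i=(e_i-e_{i-1})/\sqrt2$ for $i\ge2$. For a path $z$ with $z(0)=0$, set

$$\mathcal P_iz(t)=z(t)-2\inf_{u\le t}\langle\alpha_i,z(u)\rangle\,\alpha_i,\qquad \mathcal P=(\mathcal P_n\cdots\mathcal P_1)^n .$$

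In place of (1.1) we take, for $s\le t$,

$$D(s,t)=\mathcal P[X(s+\cdot)-X(s)](t-s),\qquad d(s,t)=\sum_{i=1}^nD_i(s,t). \tag{1.3}$$

These will be seen to extend to continuous symmetric functions of two points of the circle. The *Brownian $n$-triangulation* is the set of chords

$$\mathcal L_n=\{\{s,t\}:\ D_1(s,t)=0\}.$$

For disjoint arcs $I=(a,b]$ and $J=(a',b']$, call the set of chords joining them the *box* $I\times J$. There is a unique locally finite measure $\nu$ on chords with

$$\nu(I\times J)=\tfrac12\,[d(a,a')+d(b,b')-d(a,b')-d(b,a')]. \tag{1.4}$$

Finally, let $\Sigma$ be the set of probability measures on the circle with an almost everywhere positive density. A chord *separates* $\sigma,\sigma'\in\Sigma$ if one of its arcs $A$ satisfies $\sigma(A)>\frac12>\sigma'(A)$. Put

$$\operatorname{dist}_\nu(\sigma,\sigma')=\nu\{\text{chords separating }\sigma\text{ and }\sigma'\}. \tag{1.5}$$

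Identifying points at distance zero and completing, we obtain a metric space $\mathcal T_n$. (This is a concrete form of the passage from measured walls to metric spaces [6].) The space $\mathcal T_1$ is the continuum random tree.

**Theorem 1.** *For each of the three classes, the random sets of chords and $X$ can be defined on one probability space so that, almost surely as $N\to\infty$:*

(a) *$\lambda(s,t)/L_N\to D(s,t)$ uniformly;*

(b) *the set of chords converges to $\mathcal L_n$ in the Hausdorff metric, and its counting measure divided by $L_N$ converges vaguely to $\nu$;*

(c) *the dual graph, with distances divided by $L_N$, converges to $\mathcal T_n$ in the Gromov–Hausdorff metric.*

For the Hausdorff metric in (b), we adjoin all degenerate pairs $\{s,s\}$ to each set.

**Theorem 2.** *Almost surely:*

(a) *$\mathcal L_n$ is the support of $\nu$ and is a maximal set of rank $n$. As a set of pairs, it has Hausdorff dimension $1/2$.*

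(b) *For all $s\ne t$ and $j$, the sum $D_n(s,t)+\cdots+D_{n-j+1}(s,t)$ is the supremum of $\nu(U)$ over Borel sets $U$ of rank at most $j$ whose chords cross $\{s,t\}$. In particular, $\nu$ determines $X=D(0,\cdot)$.*

(c) *$\mathcal T_n$ is a compact geodesic space. For $n\ge2$, its topological and Hausdorff dimensions both equal $n$.*

Theorem 1(a) gives a meaning to the quantities computed in [26]. The two Painlevé V distributions found there are the limit laws of $\lambda_1(0,\tau)/L_N$ and $\lambda_n(0,\tau)/L_N$. The areas under the lowest and highest paths are the limits of their averages over $\tau$.

The case $n=2$ concerns random surfaces. A *nonpositively curved quadrangulation*, or squaregraph, is a connected simple plane graph whose bounded faces are 4-cycles and whose inner vertices have degree at least four. Its perimeter is the length of the walk around its outer face, and we root it at a corner of that face. These graphs are exactly the planar duals of matchings of rank at most two [3]. The chords are recovered by joining the midpoints of opposite sides in every face.

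**Theorem 3.** *The uniform rooted nonpositively curved quadrangulation of perimeter $N$, with distances divided by $\sqrt{N/2}$, converges in distribution to $\mathcal T_2$ in the Gromov–Hausdorff metric. Almost surely, $\mathcal T_2$ is homeomorphic to a closed disc. The expected number of faces is asymptotic to $\pi^{-1}N\log N$.*

In Section 2, we derive the discrete form of (1.3) from a theorem of Pfannerer, Rubey and Westbury [22]. In Section 3, we show that the coding paths converge to $X$. This controls only the number of chords in a box, up to $o(L_N)$, and two difficulties remain.

The first is that a single chord is invisible on this scale, yet it can change the Hausdorff limit. In Section 4, we show that for almost every $X$, no small perturbation of the path can put even one chord in a null box. The description of $\mathcal L_n$ and its maximality are deduced from this.

The second is that, for $n\ge2$, the circle runs only along the boundary of the dual and $d$ gives only boundary distances. These are known to determine a nonpositively curved quadrangulation [14], but we need a stable version in every dimension. In Section 5, we show that the whole dual is a Lipschitz function of its boundary distances, with a constant depending only on $n$. Section 6 treats quadrangulations.

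## 2. Chord diagrams and paths.

2.1. *Matchings.* From now on, a *matching* is a finite set of chords of rank at most $n$ with distinct endpoints, which we take in $(0,1]$. The chords of $M(s,t)$ define a permutation. By Greene's theorem [12], $\lambda(s,t)$ is its Robinson–Schensted shape, so it lies in $\mathcal C$.

Adding a chord to a set increases each maximum in (1.2) by $0$ or $1$. Hence adding or deleting one chord changes each $\lambda_i$ by at most one. In particular,

$$|\lambda_i(s,t)-\lambda_i(s,t')|\le|M(t,t')|,\qquad \sum_i\lambda_i(s,t)=|M(s,t)|. \tag{2.1}$$

We call the step function $w(t)=\lambda(0,t)$ the *path* of $M$. For a given set of $N$ endpoints, $M\mapsto w$ is a bijection onto the $N$-step walks in $\mathcal C\cap\mathbb Z^n$ from $0$ to $0$ with steps $\pm e_i$. This is Sundaram's bijection; see [7, 17, 22].

Walks with steps $\pm e_i$ are words in the crystal of the vector representation of $Sp(2n)$. On them, $\mathcal P_i$ acts as the largest possible power of the $i$th raising operator. The word defining $\mathcal P$ is a reduced word for the longest element of the Weyl group, so $\mathcal P$ takes a walk to the highest weight walk in its component [4].

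The *promotion* of a closed walk in $\mathcal C$ is obtained by deleting its first step, applying $\mathcal P$ to the rest and appending the step back to $0$. Theorem 3.3 of [22] says that promotion corresponds to rotation of the matching, that is, to moving the origin past the first endpoint.

A crystal operator applied to a word either fixes a given final segment or acts on that segment as the same operator. It therefore does not change the image of the segment under $\mathcal P$. So we may iterate the theorem, and we obtain

$$\lambda(s,t)=\mathcal P[w(s+\cdot)-w(s)](t-s),\qquad 0\le s\le t\le1. \tag{2.2}$$

2.2. *The measure of a path.* Let $x:[0,1]\to\mathcal C$ be continuous with $x(0)=x(1)=0$, and define $D$ and $d$ from it by (1.3). We say that matchings $M_N$ *approximate* $x$, at scales $\ell_N\to\infty$, if their paths satisfy $w_N/\ell_N\to x$ uniformly. (Here $N$ is only an index.)

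Such matchings exist. Given $\ell$, choose $m$ so that $x$ varies by at most $1/\ell$ on each interval $[j/m,(j+1)/m]$. Round the coordinates of $\ell x(j/m)$ down. Join consecutive lattice points by at most $n$ steps inside $\mathcal C$, passing through their coordinatewise maximum. This is the path of a matching with

$$\sup|w/\ell-x|=O(1/\ell),\qquad\text{at most $n$ endpoints in each interval.} \tag{2.3}$$

The map $\mathcal P$ is positively homogeneous and Lipschitz in the uniform norm. So, by (2.2), for every approximating sequence,

$$\lambda^N/\ell_N\to D,\qquad |M_N(s,t)|/\ell_N\to d(s,t)\qquad\text{uniformly.} \tag{2.4}$$

It follows that $D$ extends to a continuous symmetric function on pairs of points of the circle, that $d$ is a pseudometric and that $|D_i(s,t)-D_i(s,t')|\le d(t,t')$.

The counting measure of a matching satisfies (1.4), with $|M(s,t)|$ in place of $d$. Hence the counting measures of the $M_N$, divided by $\ell_N$, converge vaguely to a measure $\nu$ satisfying (1.4). This uses only the second limit in (2.4). Since $d$ is continuous, the chords with a given endpoint are $\nu$-null, and

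$$d(s,t)=\nu\{\text{chords crossing }\{s,t\}\}. \tag{2.5}$$

Crossing is an open condition, so the support of $\nu$ has rank at most $n$.

2.3. *Multiple chords.* Consider a multigraph on the points $(a-\frac12)/N$ whose set of chords has rank at most $n$. Split each point into nearby points, one for each chord ending there, so that chords which shared an endpoint do not cross. The result is a matching with the same crossings. If there were no multiple chords, it also has the same dual graph.

Let $\mu^a=\lambda(0,a/N)$. At the $a$th point, the chords going to earlier points come first. Let $\kappa^a$ be the value of the path after these and before the others. Write $\kappa\prec\mu$ for $0\le\kappa_1\le\mu_1\le\kappa_2\le\cdots\le\kappa_n\le\mu_n$.

By the Robinson–Schensted–Knuth correspondence for a staircase ([17], Section 4), this is a bijection from the multigraphs onto the integer sequences with

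$$0=\mu^0\succ\kappa^1\prec\mu^1\succ\kappa^2\prec\cdots\succ\kappa^N\prec\mu^N=0. \tag{2.6}$$

The degree of the $a$th point is $\sum_i(\mu_i^{a-1}+\mu_i^a-2\kappa_i^a)$.

## 3. Convergence of the paths.

3.1. *A common form for the three classes.* Give a multigraph probability proportional to $q^{2m}$, where $m$ is its number of chords counted with multiplicity and $2^{-1/2}\le q<1$. Its underlying set $S$ then has weight $(q^2/(1-q^2))^{|S|}$. Given $S$, the multiplicities are independent geometric variables with mean $1/(1-q^2)$.

For $q=2^{-1/2}$, the set $S$ is uniform in the second class. All $n$-triangulations of the $N$-gon have the same size [10, 21]. So we can choose $q=q_N\to1$ so fast that $S$ coincides with a uniform $n$-triangulation outside an event of probability $N^{-2}$. The estimates below are uniform in $q$.

Put $\rho=(1,2,\dots,n)$ and $Y_a=\mu^a+\rho$. If $k=\kappa+\rho$ and $y=\mu+\rho$, the indicator of $\kappa\prec\mu$ is $\det(\mathbf 1_{k_i\le y_j})$. Summing over the $\kappa^a$ by the Cauchy–Binet formula, we see that $Y$ is a bridge from $\rho$ to $\rho$ with one-step weights proportional to

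$$\det\big(q^{|y_i-y'_j|}-q^{y_i+y'_j}\big).$$

Let $W$ be the group of signed permutations. Let $S_a$ be the random walk whose step $\xi$ has independent coordinates with law proportional to $q^{|j|}$ on $\mathbb Z$. As this law is $W$-invariant, the $a$-step weights may be taken to be

$$p_a(y,y')=\sum_{g\in W}\det g\ \mathbb P(y+S_a=gy'). \tag{3.1}$$

For uniform matchings, the same description holds with $\xi$ uniform on the vectors $\pm e_i$.

Let $v$ be the variance of $\xi_1$, let $\psi$ be the characteristic function of $\xi$ and put $\ell=\sqrt{vN}$. For multigraphs and matchings, respectively,

$$v=\frac{2q}{(1-q)^2},\quad\psi=\prod_i\frac1{1+v(1-\cos\theta_i)};\qquad\qquad v=\frac1n,\quad\psi=\frac1n\sum_i\cos\theta_i .$$

3.2. *Finite-dimensional distributions.* Set $\Delta(y)=\prod_iy_i\prod_{i<j}(y_j^2-y_i^2)$, which has degree $n^2$, and $\gamma=2n^2+n$. Harish-Chandra's formula [13] gives

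$$\sum_{g\in W}\det g\ e^{i\langle gy,\theta\rangle}=\text{const}\cdot\Delta(y)\Delta(\theta)H(y,\theta),$$

where $H$ is the Fourier transform of an orbital probability measure. It is real and continuous, $|H|\le1$, $H(0,\theta)=1$ and $H(ry,\theta)=H(y,r\theta)$. By Fourier inversion,

$$p_a(y,y')=c\,\Delta(y)\Delta(y')\int_{[-\pi,\pi]^n}H(y,\theta)H(y',\theta)\,\psi(\theta)^a\Delta(\theta)^2\,d\theta. \tag{3.2}$$

If we integrate over $\mathbb R^n$ and replace $\psi^a$ by $e^{-\tau|\theta|^2/2}$, the same formula gives the transition density of Brownian motion killed on leaving $\mathcal C$. Write this density as $\Delta(x)\Delta(x')k_\tau(x,x')$. Then $k_\tau$ is bounded and continuous, and $k_\tau(0,x)$ is a constant times $\tau^{-\gamma/2}e^{-|x|^2/2\tau}$. Letting the initial and final points tend to zero, as in [26], we find that $(X(\tau_1),\dots,X(\tau_m))$ has density

$$\frac1{k_1(0,0)}\prod_{j=0}^mk_{\tau_{j+1}-\tau_j}(x^j,x^{j+1})\prod_{j=1}^m\Delta(x^j)^2, \tag{3.3}$$

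where $x^0=x^{m+1}=0$, $\tau_0=0$ and $\tau_{m+1}=1$.

For multigraphs, $0<\psi(\theta)\le(1+cv|\theta|^2)^{-1}$ on $[-\pi,\pi]^n$. Substitute $\theta\to\theta/\ell$ in (3.2). If $a/N\to\tau>0$, $y/\ell\to x$ and $y'/\ell\to x'$, dominated convergence gives

$$\frac{\ell^{\gamma}\,p_a(y,y')}{\Delta(y)\Delta(y')}\to k_\tau(x,x'). \tag{3.4}$$

The left side is also bounded, uniformly in $y$ and $y'$, for $a\ge N/2$ and large $N$.

For matchings, $p_a(y,y')$ vanishes unless $a+\sum(y_i+y_i')$ is even. In that case, the integrand is invariant under translation by $(\pi,\dots,\pi)$ on the torus. The integral is then twice the integral over $\{\psi>0\}$, where the same bound on $\psi$ holds. So (3.4) holds with a factor $2$, which compensates for the parity restriction.

In both cases, the suitably normalized point probabilities of $Y/\ell$ converge to (3.3). By Scheffé's lemma, the finite-dimensional distributions converge to those of $X$.

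3.3. *Tightness.* Let $1\le a\le N/2$. By (3.4) and the bound after it,

$$\mathbb P(Y_a=y)=\frac{p_a(\rho,y)\,p_{N-a}(y,\rho)}{p_N(\rho,\rho)}\le C\Delta(y)\,p_a(\rho,y).$$

With $F(y)=\Delta(y)|y|^4$, it follows from (3.1) that $\mathbb E|Y_a|^4\le C\,\mathbb EF(\rho+S_a)$. The polynomial $y\mapsto\mathbb EF(y+S_a)$ is antisymmetric under $W$, so it has no terms of degree less than $n^2$. Since $F$ has degree $n^2+4$, only moments of $S_a$ of order at most four occur in it. Therefore

$$\mathbb E|Y_a|^4\le C(va)^2. \tag{3.5}$$

We now use rotation invariance, as is often done for trees (see, e.g., [8]). Write $M'_N$ for the uniform matching or the split multigraph. The variable $|M'_N(a/N,b/N)|$ has the law of $\sum_i\mu_i^{b-a}$. By (2.1) and (3.5),

$$\mathbb E|\mu^b-\mu^a|^4\le Cv^2(b-a)^2,$$

which is Kolmogorov's criterion for $\mu/\ell$. Between consecutive times $a/N$, the path moves by at most the degree of a point. By (3.5) with $a=1$, the largest degree is $o(\ell)$ in probability. Hence the path of $M'_N$, divided by $\ell$, converges in distribution to $X$ in the uniform norm.

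By (2.4), the rotation invariance passes to the limit:

$$D(s,s+\cdot)\ \text{has the law of }X\text{ for every }s. \tag{3.6}$$

With (3.3), this gives $\mathbb E\,d(s,t)^p\le C_p|t-s|^{p/2}$ for all $p\ge1$. So $X$, and with it $d$ and $D$, is Hölder continuous of every order $\beta<1/2$.

3.4. *Removing the multiplicities.* Let $M_N\subset M'_N$ consist of one copy of each chord. The multiplicities, multiplied by $1-q^2$, have mean one and uniformly exponential tails. By Bernstein's inequality, for each $\varepsilon>0$, with probability tending to one,

$$\big|(1-q^2)|M'_N(s,t)|-|M_N(s,t)|\big|\le\varepsilon|M_N(s,t)|+C_\varepsilon\log N$$

for all $s,t\in N^{-1}\mathbb Z$. Now $(1-q^2)\ell=(1+q)\sqrt{2qN}\sim L_N$. For uniform matchings, we have simply $M_N=M_N'$ and $\ell=L_N$.

By Skorokhod's representation, we may therefore assume in all three cases that, almost surely,

$$M'_N\text{ approximates }X,\qquad M_N\subset M'_N,\qquad |M_N(s,t)|/L_N\to d(s,t)\ \text{ uniformly.} \tag{3.7}$$

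For large $N$, the matching $M_N$ is the split form of the set in Theorem 1. So it suffices to prove that theorem for $M_N$. The vague convergence in (b) already follows from (3.7).

## 4. The Brownian $n$-triangulation.

4.1. *Empty boxes.* We show that almost every $X$ has the following property.

(4.1) *Every sequence of matchings approximating $X$ converges to the support of $\nu$ in the Hausdorff metric.*

By vague convergence, each chord of the support is a limit of chords of the matchings. It remains to show that a null box, whose arcs have rational endpoints and disjoint closures, eventually contains no chord at all. By (2.4), the matchings rotated by $a$ approximate $D(a,a+\cdot)$. So, by (3.6), we may assume that the box is

$$I\times J=(0,s]\times(s+u_1,s+u_2],\qquad 0<u_1<u_2<1-s.$$

Write $\mathcal P=\mathcal P_{i_r}\cdots\mathcal P_{i_1}$, where $r=n^2$. Put $z^0=X(s+\cdot)-X(s)$ and

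$$z^k=\mathcal P_{i_k}z^{k-1},\qquad f_k=\langle\alpha_{i_k},z^{k-1}\rangle,\qquad m_k(u)=-\inf_{[0,u]}f_k .$$

Then $D(s,s+u)=X(s+u)-X(s)+2\sum_km_k(u)\alpha_{i_k}$. Among the $\alpha_i$, only $\alpha_1$ has a nonzero sum of coordinates. Summing coordinates therefore gives

$$\tfrac12[d(0,s)+d(s,s+u)-d(0,s+u)]=\sum_{k:\,i_k=1}m_k(u).$$

The left side is the mass of $(0,s]\times(s,s+u]$. Hence

$$\nu(I\times J)=\sum_{k:\,i_k=1}\Big(\inf_{[0,u_1]}f_k-\inf_{[u_1,u_2]}f_k\Big)^+ . \tag{4.2}$$

By (2.2), the same formula, applied to the path of a matching, gives exactly the number of its chords in the box.

Each difference in (4.2) is a continuous function of the path. Suppose that none of them vanishes at $X$. If the box is null, they are then all strictly negative. They remain so for nearby paths, and the box is eventually empty. Thus it is enough to show that each difference vanishes with probability zero.

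The law of $z^0$ on $[0,u_2]$ is absolutely continuous with respect to Wiener measure, so we may take $z^0$ to be Brownian motion. Let $h_k=f_k(u_1)+m_k(u_1)$. For $u\ge u_1$,

$$m_k(u)-m_k(u_1)=\Big(-h_k-\inf_{[u_1,u]}\big(f_k-f_k(u_1)\big)\Big)^+ .$$

By induction, the increments of $f_k$ after $u_1$ are determined by $h_1,\dots,h_{k-1}$ and the increments of $z^0$ after $u_1$. The latter are independent of $(h_1,\dots,h_r)$. The $k$th difference vanishes exactly when

$$h_k=-\inf_{[u_1,u_2]}\big(f_k-f_k(u_1)\big).$$

So it suffices to know that $(h_1,\dots,h_r)$ has a density.

Up to constant factors, the numbers $m_k=m_k(u_1)$ are the string coordinates of $z^0$ on $[0,u_1]$. A theorem of Biane, Bougerol and O'Connell ([5], Section 5.2) says that, given $\Lambda=\mathcal Pz^0(u_1)$, they are uniformly distributed on an $r$-dimensional polytope. Since $z^{k-1}(u_1)=\Lambda-2\sum_{l\ge k}m_l\alpha_{i_l}$, we have

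$$h_k=\langle\alpha_{i_k},\Lambda\rangle-m_k-2\sum_{l>k}\langle\alpha_{i_k},\alpha_{i_l}\rangle\,m_l .$$

For fixed $\Lambda$, this is an invertible triangular affine map. So the $h_k$ have a joint density, and (4.1) is proved.

4.2. *The zero set of the lowest coordinate.* Take any matchings approximating $X$ at scales $\ell_N$. A chord $\{s,t\}$ in the support of $\nu$ is a limit of chords $\{s_N,t_N\}$ of the matchings. The chords crossing $\{s_N,t_N\}$ have rank at most $n-1$, so $\lambda_1^N(s_N,t_N)\le1$. Hence $D_1(s,t)=0$.

Conversely, suppose that $s\ne t$ and $D_1(s,t)=0$. By deleting $\lambda_1^N(s,t)=o(\ell_N)$ chords, we can make those with exactly one endpoint in $(s,t]$ have rank at most $n-1$. We can then insert a chord with endpoints just after $s$ and $t$, and the rank stays at most $n$. These operations change the path by $o(\ell_N)$, so the new matchings also approximate $X$. By (4.1), the chord $\{s,t\}$ lies in the support of $\nu$.

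Thus the support is $\mathcal L_n$. Since $M_N$ and $M'_N$ are at Hausdorff distance $O(1/N)$, Theorem 1(b) follows from (4.1).

4.3. *Exceptional chords.* Let $s,t,t'$ be at mutual distance at least $\delta>0$. From (3.3) and (3.6), with constants depending on $\delta$,

$$\mathbb P(D_1(s,t)\le\varepsilon)\le C\varepsilon^3,\qquad \mathbb P(D_2(s,t)\le\varepsilon)\le C\varepsilon^{10},$$

$$\mathbb P(D_1(s,t)\le\varepsilon,\ D_1(s,t')\le\varepsilon)\le C\varepsilon^6 .$$

(The second bound, for $n\ge2$, comes from the factor $x_1^2x_2^2(x_2^2-x_1^2)^2$ in $\Delta^2$.)

Fix $\beta<1/2$. For all small $h$, the function $D$ varies by at most $h^\beta$ on any square of side $h$. Take $\varepsilon=h^\beta$ and a dyadic grid of mesh $h$. The expected numbers of pairs or triples of grid points at which the three events occur are

$$O(h^{3\beta-2}),\qquad O(h^{10\beta-2}),\qquad O(h^{6\beta-3}).$$

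Apply Markov's inequality and the Borel–Cantelli lemma, and let $\beta\uparrow1/2$ and $\delta\downarrow0$. We find that, almost surely, $\dim\mathcal L_n\le1/2$,

$$D_2(s,t)>0\quad\text{for all }s\ne t\qquad(n\ge2), \tag{4.3}$$

and the points that are endpoints of two chords of $\mathcal L_n$ form a set of dimension zero.

By (2.5), the chords with exactly one endpoint in an arc of length $h$ have mass $O(h^\beta)$. The mass distribution principle then gives $\dim\mathcal L_n\ge1/2$. The same bound shows that the chords with an endpoint in a set of dimension zero are null. Therefore

(4.4) *$\nu$-almost every chord shares no endpoint with another chord of $\mathcal L_n$.*

4.4. *Greene's formula in the limit.* Let $G_j(s,t)$ be the supremum in Theorem 2(b), and let $g_j^N(s,t)$ be the maximum in (1.2) for $M_N$. We show that, whenever (3.7) holds,

$$g_j^N(s,t)/L_N\to G_j(s,t). \tag{4.5}$$

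Let $\omega(h)$ be the maximum of $d$ over pairs at distance at most $h$. For small $h$, at most $(4\omega(h)+o(1))L_N$ chords of $M_N(s,t)$ have an endpoint within $h$ of $s$ or $t$. Indeed, each of them has exactly one endpoint in one of four arcs of length $h$. The same holds for $M'_N$ at its own scale.

For the upper bound, remove these chords from an optimal set for $g_j^N$, and pass to a subsequence along which what remains has a Hausdorff limit $U$. Then $U$ has rank at most $j$ and its chords cross $\{s,t\}$. Vague convergence gives $\limsup g_j^N/L_N\le G_j+4\omega(h)$, and we let $h\to0$.

For the lower bound, we first observe that two crossing chords of $M'_N$ cannot converge, along a subsequence, to the same chord $\{a,b\}$. If they did, then for large $N$ every chord of $M'_N(a,b)$ with no endpoint within $h$ of $a$ or $b$ would cross both. Such chords would have rank at most $n-2$. This would give $D_1(a,b)+D_2(a,b)\le4\omega(h)$ for all small $h$, contrary to (4.3).

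Now take $U$ as in Theorem 2(b). Let $F\subset U\cap\mathcal L_n$ be a compact set of chords having the property in (4.4). We claim that $F$ has an open neighborhood $V$, consisting of chords that cross $\{s,t\}$, such that $M_N\cap V$ has rank at most $j$ for large $N$.

If not, some families of $j+1$ pairwise crossing chords of the $M_N$ converge to chords of $F$. The limits are distinct, by the last observation, and they share no endpoints. So they cross pairwise, which is impossible in $U$.

It follows that $\liminf g_j^N/L_N\ge\nu(V)\ge\nu(F)$. By (4.4), we can take $\nu(F)$ as close to $\nu(U)$ as we like. This proves (4.5).

Taking $M_N=M'_N$ and $L_N=\ell_N$ in (4.5) and comparing with (2.4), we get Theorem 2(b). Then (4.5) for the original $M_N$ gives Theorem 1(a); the convergence is uniform by (2.1) and (3.7).

Finally, if $\{s,t\}\notin\mathcal L_n$, then

$$G_{n-1}(s,t)=d(s,t)-D_1(s,t)<d(s,t).$$

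By (2.5), the chords of $\mathcal L_n$ crossing $\{s,t\}$ must have rank $n$. Adding $\{s,t\}$ would therefore raise the rank to $n+1$. This completes the proof of Theorem 2(a).

## 5. The dual space.

5.1. *Vertices and measures.* Let $M$ be a matching. The distance between two vertices of its dual graph is the number of chords at which they differ. Indeed, among the arcs chosen by the first and not by the second, a minimal one can always be switched.

Say that a chord *bisects* $\sigma\in\Sigma$ if both its arcs have mass $1/2$. If no chord of $M$ bisects $\sigma$, the arcs of mass greater than $1/2$ form a vertex.

Every vertex arises in this way. To see this, put nonnegative weights of total one on the chosen arcs, and let $A$ be minimal among those of positive weight. Every other arc of positive weight meets $A$ without being contained in it. So it contains one of two points taken just inside the ends of $A$, while $A$ contains both. One of these two points is therefore covered by weight greater than $1/2$. By the minimax theorem, some probability measure on the gaps between the endpoints gives every chosen arc mass greater than $1/2$. We can spread it out to an element of $\Sigma$.

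The chords bisecting a given $\sigma$ cross pairwise, so at most $n$ of them lie in the support of $\nu$. They are therefore null, and (1.5) satisfies the triangle inequality.

5.2. *Dependence on the boundary distances.* Let each of $\nu$ and $\nu'$ be either the measure of a continuous path or a multiple of the counting measure of a matching. Let $d$ and $d'$ be the corresponding functions in (1.4). We show that

$$\sup_{\sigma,\sigma'\in\Sigma}|\operatorname{dist}_\nu(\sigma,\sigma')-\operatorname{dist}_{\nu'}(\sigma,\sigma')|\le16n^2\sup|d-d'|. \tag{5.1}$$

Let $S$ be the open set of chords separating $\sigma$ and $\sigma'$. Each has a distinguished arc $A$, with $\sigma(A)>\frac12>\sigma'(A)$. Any two distinguished arcs meet, and so do the opposite arcs. So two chords of $S$ either cross or have nested arcs.

If $A\subset A'$ are distinguished, then so is every arc between them. The chords of these arcs form a closed box contained in $S$. By Dilworth's theorem, a finite subset of $S$ of rank at most $n$ is a union of $n$ chains. It is therefore covered by $n$ such boxes, spanned by its own chords.

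The same is true of a compact subset $F\subset S$ of rank at most $n$. We take an increasing sequence of finite subsets with dense union, and then a subsequence along which the $2n$ spanning chords converge in $F$.

Since $S$ is open, the closed boxes can be enlarged to half-open ones. By inner regularity,

$$\operatorname{dist}_\nu(\sigma,\sigma')=\sup\{\nu(B_1\cup\cdots\cup B_n):\ B_1,\dots,B_n\text{ boxes contained in }S\},$$

and likewise for $\nu'$. The endpoints of the arcs of $n$ boxes cut the circle into at most $4n$ pieces. So their union is a disjoint union of at most $8n^2$ boxes. By (1.4), the two measures differ by at most $2\sup|d-d'|$ on each of these. This gives (5.1).

Now let $\nu$ come from $X$, and let $\nu'$ be the counting measure of a matching $M$ divided by $L$. Put

$$\eta=16n^2\sup_{s,t}\big|d(s,t)-|M(s,t)|/L\big|.$$

The measures $\sigma$ bisected by no chord of $M$ define a correspondence, of distortion at most $\eta$, between the rescaled dual graph and a subset of $\mathcal T_n$. Any $\sigma$ can be perturbed to such a measure, from which no chord of $M$ separates it. So, by (5.1), the subset is $\eta$-dense. Hence

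$$d_{GH}\big(L^{-1}\operatorname{dual}(M),\,\mathcal T_n\big)\le2\eta. \tag{5.2}$$

With (3.7), this proves Theorem 1(c). It also shows that $\mathcal T_n$ is compact and geodesic, since it is complete and is a limit of finite connected graphs whose edge lengths tend to zero.

5.3. *Dimension.* Fix $\beta<1/2$. For large $\ell$, take the matching $M$ of (2.3), with $m$ of order $\ell^{1/\beta}$. By (2.2) and (5.2), the space $\mathcal T_n$ is covered by balls of radius $O(1/\ell)$, one for each vertex of the dual of $M$.

The vertices are binary vectors indexed by the chords. By Pajor's form of the Sauer–Shelah lemma, their number is at most the number of sets of chords on which all patterns occur. The chords in such a set cross pairwise, so we count pairwise crossing sets.

If $s$ and $t$ are within $2h$ of each other and $h\ge1/m$, then $|M(s,t)|\le C\ell h^\beta$. So there are at most $Ch^{-1}\ell h^\beta$ chords of length between $h$ and $2h$, and each is crossed by at most $C\ell h^\beta$ others. There are $O(m)$ chords shorter than $1/m$, each crossed by $O(1)$ others. Summing over dyadic $h$, the number of vertices is at most

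$$Cm+C\sum_hh^{-1}(\ell h^\beta)^n\le C(\ell^n+\ell^{1/\beta})\log\ell .$$

Thus the Hausdorff dimension of $\mathcal T_n$ is at most $\max(n,2)$.

For the lower bound, recall that $\mathcal L_n$ has rank $n$. So we can cut the circle into consecutive arcs $I_1,\dots,I_n,J_1,\dots,J_n$ with $a_j=\nu(I_j\times J_j)>0$. For $r\in(0,\infty)^n$, let $\sigma_r$ give mass $1/2n$ to each arc. We take it uniform on $J_j$, and with normalized distribution function $u^{r_j}$ on $I_j$, where $u\in[0,1]$ is a linear coordinate.

Only chords in the boxes $I_j\times J_j$ can separate two of these measures. For a chord inside the $j$th box, the heavier arc depends only on $r_j$, and it switches exactly once as $r_j$ increases. The mass of the chords that have switched is continuous in $r_j$, because bisecting chords are null. Hence $\mathcal T_n$ contains an isometric copy of $\prod_j[0,a_j]$ with the $\ell^1$ metric.

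The topological dimension is therefore at least $n$. It never exceeds the Hausdorff dimension, so Theorem 2(c) follows.

## 6. Nonpositively curved quadrangulations.

6.1. *The limit is a disc.* Let $n=2$, and draw the chords as straight segments in the closed unit disc $\overline{\mathbb D}$. A vertex of the dual of a matching selects, for each chord, one of the two open convex regions into which it cuts $\mathbb D$. Any two of these regions meet.

Any three also meet. Indeed, two of the three chords do not cross, so their regions $R_1$ and $R_2$ are either nested or cover $\mathbb D$. The first case is immediate. In the second, the third region is connected and meets both, so it meets $R_1\cap R_2$.

By Helly's theorem, all the selected regions have a common point. Thus the vertices are exactly the cells of the drawing, and the dual graph is the planar dual. The convergence in Theorem 3 is therefore a case of Theorem 1(c).

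For $p\in\mathbb D$, let $\sigma_p$ be the law of the point where a uniformly directed ray from $p$ meets the circle. The heavier arc of a chord is the one on the side of $p$. So $\operatorname{dist}_\nu(\sigma_p,\sigma_{p'})$ equals

$$\delta(p,p')=\nu\{\text{chords with $p$ and $p'$ strictly on opposite sides}\}.$$

The chords through any one point are null. So this formula defines a pseudometric on $\overline{\mathbb D}$, which agrees with $d$ on the circle.

We check that $\delta(p,p')\to0$ as $p'\to p$. For $p\in\mathbb D$, this follows from dominated convergence. Let $p=s$ be on the circle, and let $p'$ lie in the cap cut off by $\{s-h,s+h\}$. Extend the segment from $s$ through $p'$ to a chord $\{s,t\}$. A chord separating $s$ from $p'$ crosses $\{s,t\}$ and has an endpoint in $(s-h,s+h)$. The points $s$ and $t$ cut this arc into at most three pieces, and the chord has exactly one endpoint in one of them. Hence $\delta(s,p')\le3\omega(h)$.

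Thus $p\mapsto\sigma_p$ extends to a continuous map $\phi:\overline{\mathbb D}\to\mathcal T_2$. Every vertex of an approximating matching comes from some $\sigma_p$. So, by (5.1), the image of $\phi$ is dense, and by compactness $\phi$ is onto.

The fibers of $\phi$ are compact. They are convex, because $\delta(p,p'')\le\delta(p,p')$ when $p''$ lies on the segment from $p$ to $p'$. By (4.3), each contains at most one point of the circle.

We finish with Moore's theorem [20], as Le Gall and Paulin [19] did for the Brownian map. It says that the quotient of the sphere by a closed equivalence relation with more than one class, whose classes are connected and have connected complements, is again a sphere. Apply it to the fibers of $\phi$ together with the single points outside $\overline{\mathbb D}$.

The circle is mapped injectively, so it becomes a Jordan curve. The exterior of the disc becomes a connected open set that is relatively closed in the complement of this curve. It is therefore one of the two complementary components. Its complement is homeomorphic to $\mathcal T_2$, and by the Schoenflies theorem it is a closed disc.

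6.2. *The expected number of faces.* The faces correspond to the crossing pairs of chords. By rotation invariance, their expected number is $N/4$ times the expected number of chords crossing the chord at the last point.

If that chord ends at the point $b+1$, deleting it leaves an arbitrary matching on $N-2$ points with $\mu_1^b=0$. The chord was crossed by $\mu^b_2$ others. If $Z_N=4^Np_N(\rho,\rho)$ is the number of matchings, the expected number of faces is therefore

$$\frac N4\,\frac{Z_{N-2}}{Z_N}\sum_{b=0}^{N-2}\mathbb E_{N-2}\big[\mu_2^b;\ \mu_1^b=0\big]. \tag{6.1}$$

By (3.4), $Z_{N-2}/Z_N\to1/16$.

In the coordinates $u=y_2-y_1$ and $u'=y_2+y_1$, the walk $Y$ becomes two simple walks with $0<u<u'$, started from $1$ and $3$. Put $B_b(u)=\binom b{(b+u)/2}$. The entries of their Karlin–McGregor determinant are $B_b(u-j)-B_b(u+j)$ with $j=1,3$. Each is $B_{b+3}(u)$ times an odd polynomial of degree at most three. So $p_b(\rho,y)$ is proportional to $\Delta(y)B_{b+3}(u)B_{b+3}(u')$, a case of the product formula in [18].

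For matchings on $N$ points, $\mathbb P(Y_b=y)$ is then proportional to

$$\Delta(y)^2B_{b+3}(u)B_{b+3}(u')B_{N-b+3}(u)B_{N-b+3}(u').$$

Put $V=b(N-b)/2N$. As $V\to\infty$, the normalized binomial factors behave like $e^{-|y|^2/2V}$ and are bounded by $Ce^{-c|y|^2/V}$. The event $\mu_1^b=0$ is the event $y_1=1$. The parity restriction affects numerator and denominator alike, so

$$\mathbb E_N\big[\mu_2^b;\ \mu_1^b=0\big]\sim\frac{\int_0^\infty y^7e^{-y^2/2V}\,dy}{\int_{\mathcal C}\Delta(y)^2e^{-|y|^2/2V}\,dy}=\frac{48V^4}{3\pi V^5}=\frac{32}\pi\Big(\frac1b+\frac1{N-b}\Big).$$

The terms with $b$ or $N-b$ bounded contribute $O(1)$. The sum in (6.1) is thus asymptotic to $(64/\pi)\log N$, and (6.1) itself to $\pi^{-1}N\log N$. This completes the proof of Theorem 3.
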